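\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Fl}{\mathscr F}
\newcommand{\Gr}{\mathcal G}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}

\title[Martin boundaries of higher rank lattices]
{Martin boundaries of higher rank lattices need not cover the classical compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
{\bf Abstract:}~Let $\Gamma$ be a lattice in a simple group of rank at least two over a local field, and let $X$ be the associated Bruhat-Tits building or symmetric space.
We show that every finitely supported admissible random walk on $\Gamma$ has an arbitrarily small, finitely supported perturbation with the following property.
For some minimal positive harmonic function, the conditioned walk almost surely accumulates at every point of the Furstenberg boundary.
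Hence the Martin compactification covers neither the group-theoretic compactification of $X$, nor any Satake compactification, nor the visual one.
This contrasts with isotropic walks and with lattices of rank one.
The perturbation is symmetric, and the characteristic of the field is arbitrary.
}

\section*{Introduction}

One reason for compactifying a symmetric space or a building $X$ is to describe its positive harmonic functions.
For Brownian motion on a symmetric space, Guivarc'h, Ji and Taylor \cite{GJT} identified the Martin compactification.
It is the maximal Satake compactification at the bottom of the spectrum, and otherwise it is the smallest compactification covering both that one and the visual one.
Guivarc'h and R\'emy \cite{GR} constructed the non-archimedean counterpart of the maximal Satake compactification from Chabauty limits of compact subgroups, as the first step of a program that was to include Martin compactifications.
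R\'emy and Trojan \cite{RT} carried out that part of the program for isotropic walks of finite range on affine buildings.
In all these cases a convergent sequence in the Martin compactification also converges in the geometric sense.

\smallskip
The next case is that of a random walk on a lattice $\Gamma$ of the isometry group.
Here the measurable theory is the expected one: almost every trajectory converges at infinity, and the limit describes the Poisson boundary \cite{Le,Ka,KM}.
In rank one the topological theory follows suit.
For a finitely supported admissible walk, the orbit map $\Gamma\to X$ extends continuously to the Martin compactification.
This is due to Ancona \cite{An} for uniform lattices, and it follows from the work of Gekhtman, Gerasimov, Potyagailo and Yang \cite{GGPY} for non-uniform finitely generated ones.
It is natural to ask whether the same holds in higher rank, at least for one of the classical compactifications.
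We prove that it does not, for any lattice, and that measures for which it fails are dense.

\smallskip
Let $\mathbf G$ be a simply connected, absolutely almost simple group of rank at least two over a local field $F$, archimedean or not.
Set $G=\mathbf G(F)$, let $\Fl$ be its Furstenberg boundary, and fix a base point $o\in X$.
A probability measure on $\Gamma$ is {\it admissible} if its support generates $\Gamma$ as a semigroup.

\medskip\noindent
{\bf Divergence theorem.}~{\it
Let $\Gamma<G$ be a lattice, let $\mu_0$ be a finitely supported admissible probability measure on $\Gamma$, and let $0<\varepsilon<1$.
There is a finitely supported symmetric probability measure $\mu_1$ on $\Gamma$ such that
$\mu=(1-\varepsilon)\mu_0+\varepsilon\mu_1$
has a minimal positive harmonic function $h$ with the following property.
Almost surely, the trajectory $(Y_n o)$ of the $h$-conditioned walk accumulates at every point of $\Fl$ in the group-theoretic compactification of $X$, and in the interior of every chamber of the visual boundary.}

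\medskip
In the archimedean case the group-theoretic compactification is the maximal Satake compactification.
Since the conditioned walk converges in the Martin compactification, we obtain:

\medskip\noindent
{\bf Non-covering theorem.}~{\it
Let $\mu$ be as above, and let $\overline X$ be the group-theoretic compactification, any Satake compactification, or the visual compactification of $X$.
Then the orbit map $\gamma\mapsto\gamma o$ has no continuous extension from the Martin compactification of $(\Gamma,\mu)$ to $\overline X$.
It does not even extend continuously to the minimal Martin boundary.}

\medskip
These results apply for instance to ${\rm SL}_3({\bf Z})$, to ${\rm SL}_3({\bf F}_q[t])$ and to all lattices of ${\rm SL}_3({\bf Q}_p)$, and $\mu$ is symmetric whenever $\mu_0$ is.

\smallskip
The proof has two parts.
The measure $\mu_1$ is carried by long elements whose Cartan projections lie near the walls of the Weyl chamber.
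A product of such elements can be steered inside the rank one spaces which lie in the boundary of the group-theoretic compactification.
By changing the wall infinitely often, we obtain a ray that spirals around the whole of $\Fl$.
The second part shows that the walk, conditioned to reach a far point of this ray, has to follow it.
The difficulty is specific to higher rank: a singular geodesic has many parallels, and any of them might offer an equally cheap route.
We keep a large amount of randomness in the ray, and show by a counting argument that a path running beside it has almost no freedom.

\smallskip
Perturbing a walk by long jumps to produce an unexpected Martin boundary is an idea of Gou\"ezel \cite{Go1}, who used it on hyperbolic groups, where the support then has to be infinite.
Large families of proximal elements in general position go back to Abels, Margulis and Soifer \cite{AMS}, and our use of them is influenced by the pivoting method of \cite{Go2}.

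\medskip\noindent
{\bf Notation.}~Throughout, $Z$ is the intersection of $\Gamma$ with the finite centre of $G$.
For a word $w$ whose letters are group elements, $|w|$ is its length, $w_i$ its $i$-th letter, and $w_{\le i}$, $w_{>i}$ are the corresponding prefix and suffix.
Inside a norm or a product, a word stands for the product of its letters.
The construction depends on an integer $m$ and a real number $R$, chosen large in this order.
The letter $D$ denotes a large constant depending only on $G$, and $C$ denotes varying constants independent of $m$ and $R$.
Constants implied by $O(\cdot)$ may depend on $m$, but not on $R$ or on the words considered.

\medskip\noindent
{\bf Structure of the paper.}~Section \ref{s1} recalls what we need on flags and Green functions.
Section \ref{s2} constructs the measure, and Section \ref{s3} the spiralling ray.
Section \ref{s4} contains the counting argument.
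Section \ref{s5} proves the two theorems and discusses their scope.

\section{Flags. Proximal representations. Green functions}\label{s1}

The facts in this section are standard.
For \ref{ss11} and \ref{ss12} we refer to \cite{Be,BQ}, and for \ref{ss13} to \cite{Dy} and \cite[\S24]{Wo}.

\subsection{Cartan projection and flags}\label{ss11}
Fix a maximal split torus $S$, a minimal parabolic subgroup $P\supset S$ and the corresponding set $\Delta$ of simple roots, so that $\Fl=G/P$.
Let $K$ be the stabilizer of $o$, a point of the apartment of $S$ which is a special vertex if $F$ is non-archimedean.
Each $g\in G$ has a Cartan decomposition $g=kak'$, with $k,k'\in K$ and $a$ a dominant element of the centralizer of $S$.
We choose one such decomposition for each $g$.
We write $\kappa(g)$ for the Cartan projection, and set
\[
\zeta(g)=kP\in\Fl,\qquad \operatorname{reg}(g)=\min_{\alpha\in\Delta}\alpha(\kappa(g)).
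\]
Multiplying $g$ on either side by a bounded element changes $\kappa(g)$ by a bounded amount.
The distance from $\zeta(ugu')$ to $\zeta(g)$ tends to $0$ when $\operatorname{reg}(g)\to\infty$, $u\to1$ and $u'$ stays bounded.

If $\operatorname{reg}(g_n)\to\infty$ and $\zeta(g_n)\to\zeta$, then $g_no$ converges to $\zeta$ in the group-theoretic compactification, whose closed orbit is $\Fl$ \cite{GJT,GR}.
In any Satake compactification it converges to the image of $\zeta$ in the closed orbit, a flag variety not reduced to a point \cite{GJT,RTW}.
If moreover $\operatorname{reg}(g_n)\ge c|\kappa(g_n)|$ for some $c>0$, then the visual cluster points of $g_no$ lie in the interior of the chamber $\zeta$.

\subsubsection{}\label{sss-levi}
For $\beta\in\Delta$, let $P_\beta=M_\beta U_\beta$ be the standard parabolic subgroup whose Levi factor has $\beta$ as its only simple root.
Let $U_\beta^-$ be the opposite unipotent radical.
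The group $M_\beta$ acts cocompactly on a tree or a rank one symmetric space $X_\beta$, with base point $o_\beta$.
The boundary of $X_\beta$ is $P_\beta/P$.
For $k\in K$, the $\beta$-{\it panel} of the flag $kP$ is $kP_\beta/P$.
It depends continuously on the flag.

For an unbounded set of values of $R>0$ there are elements $z_\beta\in S$, central in $M_\beta$, such that
\[
\beta(z_\beta)=1,\qquad |\alpha(z_\beta)|_F=e^{R}\quad(\alpha\in\Delta,\ \alpha\ne\beta).
\]
We obtain them by evaluating at one scalar the cocharacters which pair to $0$ with $\beta$ and to one fixed positive integer with the other simple roots.
Then $z_\beta^{-1}=w_0z_{\iota\beta}w_0^{-1}$, where $\iota$ is the opposition involution and $w_0$ represents the longest element of the Weyl group.

\subsection{Proximal representations}\label{ss12}
By Tits \cite[Th\'eor\`eme 7.2]{Ti}, for each $\alpha\in\Delta$ there is an absolutely irreducible $F$-representation $V_\alpha$ of $\mathbf G$ with the following properties.
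Its highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and its highest weight space is a line $Fv_\alpha$.
Every other weight is obtained from $\chi_\alpha-\alpha$ by subtracting simple roots.

We give $V_\alpha$ the Euclidean, Hermitian or maximum norm of a basis of weight vectors, and denote the operator norm by $\|\cdot\|_\alpha$.
The projective distance between unit vectors is $|x\wedge y|$.
Set $\gap_\alpha(g)=\log(\|g\|_\alpha^2/\|\Lambda^2g\|_\alpha)$.
Then
\begin{equation}\label{e-norm}
\log\|g\|_\alpha=\chi_\alpha(\kappa(g))+O(1),\qquad
\alpha(\kappa(g))-O(1)\le\gap_\alpha(g)\le D\,\alpha(\kappa(g))+O(1).
\end{equation}
In $V_\alpha$, the element $z_\beta$ is a scalar multiple of $\pi_{\alpha\beta}+O(e^{-R})$, where $\pi_{\alpha\beta}$ is a non-zero projection independent of $R$.
For $\alpha\neq\beta$ it has rank one and image $Fv_\alpha$.

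The {\it loss} of a word $w$ is
\[
f_\alpha(w)=\sum_i\log\|w_i\|_\alpha-\log\|w\|_\alpha\ \ge0 .
\]
The loss of a subword of $w$ is at most that of $w$.

\subsection{Green functions}\label{ss13}
Let $\mu\ge(1-\varepsilon)\mu_0$ be a finitely supported probability measure on $\Gamma$.
As $\Gamma$ is not amenable, some convolution power of $\mu_0$ has norm less than $1$ on $\ell^2(\Gamma)$.
The same power of $\mu$ then has norm bounded away from $1$, so that
\begin{equation}\label{e-rho}
\mu^{*N}(\gamma)\le C\rho^N\qquad(\gamma\in\Gamma,\ N\geq 0),
\end{equation}
where $C$ and $\rho<1$ depend only on $\mu_0$ and $\varepsilon$.
The Green function $\Gr(x,y)=\sum_N\mu^{*N}(x^{-1}y)$ is the total weight of the finite paths from $x$ to $y$.
It satisfies
\begin{equation}\label{e-green}
\Gr(x,u)\,\Gr(u,y)\le\Gr(1,1)\,\Gr(x,y),\qquad \mu^{*N}(x^{-1}u)\,\Gr(u,y)\le\Gr(x,y).
\end{equation}

The Martin compactification is the smallest compactification of $\Gamma$ on which all the functions $y\mapsto\Gr(x,y)/\Gr(1,y)$ extend continuously.
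Its boundary points are positive harmonic functions $h$ with $h(1)=1$.
For any such function $h$, let ${\bf P}^h$ be the law of the chain started at $1$ with transition probabilities $\mu(x^{-1}y)h(y)/h(x)$.
Then $h$ is an average of minimal harmonic functions, and ${\bf P}^h$ is the corresponding average of laws.
If $h$ is minimal, the chain converges ${\bf P}^h$-almost surely to the point $h$ of the Martin boundary.

\section{Construction of the random walk}\label{s2}

We first fix finitely many controls, which depend only on $G$.
We then realize each of them by $m$ elements of $\Gamma$ in general position.

\subsection{Controls}\label{ss21}
For each $\beta$ there are a compact set $\mathscr T_\beta\subset M_\beta$ and a number $d_0$ with the following property.
For every $y\in X_\beta$ there is $t\in\mathscr T_\beta$ such that
\begin{equation}\label{e-step}
d(t\,n\,o_\beta,y)\le\max\{d(o_\beta,y)-1,\ d_0\}
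\quad\text{for all $n\in M_\beta$ with $d(no_\beta,o_\beta)\le1$.}
\end{equation}
Indeed, suppose that $M_\beta o_\beta$ is $c$-dense.
It suffices to put $to_\beta$ within $c$ of the point of $[o_\beta,y]$ at distance $\min\{c+2,d(o_\beta,y)\}$ from $o_\beta$.

Choose a small open neighbourhood $\Omega$ of $1$ in $G$.
We require that, for all $\beta$, every element of $\Omega^2$ can be written $u^-nu^+\in U_\beta^-M_\beta U_\beta$, with the three factors in fixed compact sets and $d(no_\beta,o_\beta)\le1$.
Let $\Omega_1$ be a compact set containing $K$ and all the sets $z_\beta^{-1}u^+z_\beta\Omega$, for all such $u^+$ and all $R$.
Finally, choose a finite set $\mathscr C\subset G$ which meets $\omega^{-1}t\Omega$ for all $\omega\in\Omega_1$, $\beta\in\Delta$ and $t\in\mathscr T_\beta$.

A {\it control} is a pair $(\beta,c)\in\Delta\times\mathscr C$.
We set $n_0=2|\Delta||\mathscr C|$.

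\subsection{Letters in general position}\label{ss22}
To each control $(\beta,c)$ we attach $m$ pairs $(g,g')\in c\Omega\times\Omega$.
Each pair defines a {\it forward letter} $gz_\beta g'$ of type $\beta$, and its inverse $(g'^{-1}w_0)z_{\iota\beta}(w_0^{-1}g^{-1})$, of type $\iota\beta$.
These $n_0m$ elements are the {\it long letters}.
Thus a long letter of type $\beta$ is written $\ell=g_\ell z_\beta g'_\ell$.
We call it $\alpha$-{\it proximal} if $\alpha\ne\beta$, and then $x_\ell$ denotes a unit vector on the line $Fg_\ell v_\alpha$.

\begin{lemma}\label{l-generic}
There is a constant $C_1$, depending only on $G$, such that for every $m$ one can find $\delta>0$ and, for each of the pairs $(g,g')$, a non-empty open subset of $c\Omega\times\Omega$ with the following properties.
They hold for all $\alpha$, whenever the pairs lie in these open sets.
\begin{enumerate}
\item[(i)] For $0\neq Y\in{\rm End}(V_\alpha)$, all but $C_1$ long letters satisfy $\|\pi_{\alpha\beta}g'_\ell Y\|\ge\delta\|Y\|$, where $\beta$ is the type of $\ell$.
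\item[(ii)] For a non-zero linear map $Y:V_\alpha\to\Lambda^2V_\alpha$, all but $C_1$ of the $\alpha$-proximal letters satisfy $|Yx_\ell|\ge\delta\|Y\|$.
\item[(iii)] For forward $\alpha$-proximal letters $b,b'$, with $b$ of type $\beta$, we have $|\pi_{\alpha\beta}g'_bx_{b'}|\ge\delta$.
If $b\ne b'$, then $|x_b\wedge x_{b'}|\ge\delta$.
\item[(iv)] For $M\in\Gamma\setminus Z$ there is a set of at most $C_1$ letters which contains $b$ or $\ell$ whenever $b,\ell$ are $\alpha$-proximal and $|x_b\wedge Mx_\ell|<\delta\|M\|_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\Lambda_y)$ be an algebraic family of linear maps on a space of dimension $d$, indexed by an irreducible variety.
For $(y_1,\dots,y_d)$ in a non-empty Zariski open set, $\bigcap_i\ker\Lambda_{y_i}$ equals the common kernel of the whole family.
Indeed, one can lower the dimension of the intersection one step at a time, and maximal rank is an open condition.

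The elements $g_\ell$ are independent parameters as $\ell$ varies, and so are the elements $g'_\ell$.
By irreducibility of $V_\alpha$, the families $Y\mapsto\pi_{\alpha\beta}g'Y$ and $Y\mapsto Ygv_\alpha$ have zero common kernel.
So, for generic parameters, a non-zero $Y$ makes the left-hand side in (i) or (ii) vanish for a bounded number of letters only.
The quantities in (iii) are generically non-zero.

For (iv), consider the families $M\mapsto gv_\alpha\wedge Mg'v_\alpha$ and $M\mapsto gv_\alpha\wedge Mgv_\alpha$.
The first has zero common kernel.
The common kernel of the second consists of the scalars: the irreducible variety $\mathbf Gv_\alpha$ would consist of eigenvectors, so it would lie in one eigenspace, and it spans $V_\alpha$.
Let $d=\dim{\rm End}(V_\alpha)$, and take $2d$ pairs $(b,\ell)$, no two of which share a letter.
For generic parameters, only scalars $M$ satisfy $x_b\wedge Mx_\ell=0$ for all these pairs.

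We have imposed finitely many non-empty Zariski open conditions.
Non-empty open subsets of $G$ are Zariski dense, so the conditions can be met with $(g,g')\in c\Omega\times\Omega$.
Compactness of the unit spheres gives a uniform $\delta$ for (i), (ii) and (iii) near such a choice.

The image of $\Gamma$ in ${\rm PGL}(V_\alpha)$ is discrete, and the kernel is $Z$.
Hence the norm one multiples of the elements of $\Gamma\setminus Z$ have compact closure containing no scalar.
After shrinking $\delta$ and the open sets, the pairs satisfying the inequality in (iv) therefore never include $2d$ pairs without shared letters.
The letters of a maximal family without shared letters form the required set.
\end{proof}

\subsection{The measure}\label{ss23}
By the Howe-Moore theorem \cite{HM}, the action of $G$ on $\Gamma\backslash G$ is mixing.
So, given non-empty open sets $O,O'\subset G$, the set $Oz_\beta O'$ meets $\Gamma$ for all large $R$.
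We can therefore choose the pairs of Lemma \ref{l-generic} so that all long letters lie in $\Gamma$.

\medskip\noindent
{\bf Definition.}~{\it We let $\mu_1$ be the uniform distribution on the long letters, and we set $\mu=(1-\varepsilon)\mu_0+\varepsilon\mu_1$.
The elements of the support of $\mu_0$ are the {\rm short letters}.}

\medskip
We regard a step of the walk as the choice of a letter, long or short.
Each long letter has probability $p=\varepsilon/(n_0m)$.

\subsubsection{}
A long letter $\ell$ of type $\beta$ satisfies $\kappa(\ell)=\kappa(z_\beta)+O(1)$.
For large $R$ we have
\begin{equation}\label{e-cond}
2\log(\|\ell\|_\alpha\|\ell^{-1}\|_\alpha)\le DR,\qquad\text{hence}\qquad \gap_\alpha(\ell g)\ge\gap_\alpha(g)-DR\quad(g\in G).
\end{equation}
If $\ell$ is $\alpha$-proximal, it is within $O(e^{-R})\|\ell\|_\alpha$ of a rank one map with image $Fx_\ell$.
Part (iii) of Lemma \ref{l-generic} then gives the usual ping-pong statement, for large $R$.

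\medskip
(PP) {\it Let $b,b'$ be forward $\alpha$-proximal letters, and let $y$ be a vector at projective distance at most $e^{-R/5}$ from $x_{b'}$.
Then $|by|\ge e^{-O(1)}\|b\|_\alpha|y|$, and $by$ is at projective distance at most $e^{-R/5}$ from $x_b$.}

\medskip
In particular, a word of given length in forward letters of one given type is determined by its product modulo $Z$.
Indeed, (PP) and (iii) identify its first letter, and one proceeds by induction.

\subsubsection{}
By Lemma \ref{l-generic}(i) there is $\delta'>0$, independent of $R$, such that for each $Y\in\Gamma$ all but $|\Delta|C_1$ long letters $\ell$ satisfy
\begin{equation}\label{e-fail}
\|\ell Y\|_\alpha\ge\delta'\|\ell\|_\alpha\|Y\|_\alpha\quad\text{for all }\alpha .
\end{equation}
In a word $\xi$, we say that a long letter $\xi_j$ {\it fails} if \eqref{e-fail} is false for $\ell=\xi_j$ and $Y=\xi_{>j}$.

\begin{lemma}\label{l-additive}
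Let $\xi$ be a word of length $N\geq1$ with $L$ long letters, of which $e$ fail.
\begin{enumerate}
\item[(i)] If a prefix $\xi'$ of $\xi$ has $L'$ letters which are $\alpha$-proximal, then $\gap_\alpha(\xi')\le DR(L'+e)+O(N)$.
\item[(ii)] Suppose that, modulo $Z$, the product of $\xi$ is a product of $k$ long letters, that $N\le\sqrt R\,k$, and that $R$ is large. Then $L\le D(k+e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply the letters from right to left.
A failing letter adds at most $DR$ to the loss, and any other letter adds $O(1)$.
So every prefix $\xi'$ has $f_\alpha(\xi')\le DRe+O(N)$ for all $\alpha$.
The $\chi_\alpha$ form a basis, so \eqref{e-norm} shows that $\kappa(\xi')$ differs from the sum of the Cartan projections of its letters by at most $DRe+O(N)$, for a larger $D$.

A letter contributes $R+O(1)$ to the root $\alpha$ if it is $\alpha$-proximal, and $O(1)$ otherwise.
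With \eqref{e-norm}, this proves (i).
Since $|\Delta|\ge2$, each long letter contributes at least $R-O(1)$ to the sum of the simple roots.
This proves (ii).
\end{proof}

We now fix $D\geq1$ large enough for the statements above, and set
\[
\varphi=\frac1{64D},\qquad\lambda=\frac\varphi8 .
\]

\section{A ray which spirals around the Furstenberg boundary}\label{s3}

We build a random infinite word $\eta$ in the forward letters.
At each step, the past determines a control, and the next letter is chosen uniformly among the $m$ letters attached to this control.
The word is cut into consecutive {\it phases} of deterministic lengths $L_1,L_2,\dots$, and all letters in phase $r$ have the same type $\beta_r$.
Put $T_r=L_1+\dots+L_r$.
We let $J_r$ be the set of integers in $[T_r-L_r/2,T_r]$.

\begin{prop}\label{p-ray}
For large $R$, the lengths and the controls can be chosen so that $T_{r-1}\le\lambda L_r$ and every outcome $\eta$ has the following properties.
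\begin{enumerate}
\item[(i)] We have $\kappa(\eta_{\le j+1})=\kappa(\eta_{\le j})+\kappa(\eta_{j+1})+O(1)$ for all $j$.
\item[(ii)] There is $c>0$ such that $\operatorname{reg}(\eta_{\le j})\ge c|\kappa(\eta_{\le j})|$ for all large $r$ and all $j\in J_r$.
\item[(iii)] For any choice of $j_r\in J_r$, every point of $\Fl$ is a cluster point of the sequence $\zeta(\eta_{\le j_r})$.
\end{enumerate}
\end{prop}

\subsection{One phase}\label{ss31}
Let $g_0=kak'$ be the product of the letters preceding phase $r$, and write $\beta=\beta_r$ and $z=z_\beta$.
Let $\zeta_r$ be any flag in the $\beta$-panel of $\zeta(g_0)$.
We show how to steer towards $\zeta_r$.
Let $y\in X_\beta$ be the point at distance $L_r/4$ from $o_\beta$ on the ray towards $k^{-1}\zeta_r\in\partial X_\beta$.

\subsubsection{}
Let $g_j$ be the product after $j$ letters of the phase.
We maintain a decomposition
\[
g_j=k\,v_j\,N_j\,\omega_j,\qquad v_j\in U_\beta^-,\quad N_j\in M_\beta,\quad\omega_j\in\Omega_1,
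\]
starting from $v_0=1$, $N_0=a$, $\omega_0=k'$.
Choose $t\in\mathscr T_\beta$ as in \eqref{e-step} for the point $N_j^{-1}y$.
Then choose $c\in\mathscr C\cap\omega_j^{-1}t\Omega$, and use the control $(\beta,c)$.
Whichever letter $b$ is drawn, we have $\omega_jb=t\,u^-nu^+z\,\omega'$ with $u^-nu^+\in\Omega^2$ and $\omega'\in\Omega$.
So we may take
\[
v_{j+1}=v_j\,(N_jt)u^-(N_jt)^{-1},\qquad N_{j+1}=N_j\,t\,n\,z,\qquad\omega_{j+1}=z^{-1}u^+z\,\omega'.
\]
The element $z$ acts trivially on $X_\beta$.
By \eqref{e-step}, the distance from $N_jo_\beta$ to $y$ drops by at least $1$ at each step until it is at most $d_0$, and it then stays at most $d_0$.

\subsubsection{}
As $z$ is central in $M_\beta$, the element $N_j$ is $az^j$ times a product of $j$ elements of a fixed compact subset of $M_\beta$.
Use a faithful representation of $G$ and a basis of weight vectors.
For $u\in U_\beta^-$, the matrix $u-1$ lowers weights by sums of simple roots which involve a root other than $\beta$.
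Conjugation by $az^j$ therefore multiplies its norm by at most $Ce^{-\operatorname{reg}(g_0)-Rj}$, while the other factors multiply it by at most $C^{j+1}$.
Summing over $j$, we get for large $R$
\begin{equation}\label{e-v}
\|v_j-1\|\le Ce^{-\operatorname{reg}(g_0)}\qquad\text{for all }j.
\end{equation}

Let $\kappa_\beta$ be the Cartan projection of $M_\beta$, with values in the half-space $\{\beta\ge0\}$.
We have $\kappa_\beta(N_{j+1})=\kappa_\beta(N_j)+\kappa(z)+O(1)$.
Hence $\alpha(\kappa_\beta(N_j))\ge\operatorname{reg}(g_0)+Rj/2$ for $\alpha\ne\beta$.
So $\kappa_\beta(N_j)$ is dominant, and equals $\kappa(N_j)$.
By \eqref{e-v}, $\kappa(g_j)=\kappa_\beta(N_j)+O(1)$.
This proves (i) of the proposition.

\subsubsection{}
We have $d(o_\beta,ao_\beta)=O(RT_{r-1})$.
If $L_r$ is large enough compared with $RT_{r-1}$, it follows that $d(N_jo_\beta,y)\le d_0$ for all $j\ge L_r/2$.
The number $\beta(\kappa_\beta(N_j))$ is proportional to $d(o_\beta,N_jo_\beta)$.
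So, for these $j$ and for large $r$, all simple roots of $\kappa(g_j)$ are at least a fixed multiple of $L_r$, while $|\kappa(g_j)|=O(RL_r)$.
This proves (ii), and shows that $\operatorname{reg}(g_0)\to\infty$ as $r\to\infty$.

Moreover, $N_jo_\beta$ is within $d_0$ of a far point of the ray towards $k^{-1}\zeta_r$.
Thus $\zeta(kN_j)$ is close to $\zeta_r$.
By \eqref{e-v} and \ref{ss11}, we conclude that
\begin{equation}\label{e-flag}
\sup_{j\in J_r}d\bigl(\zeta(\eta_{\le j}),\zeta_r\bigr)\longrightarrow0\qquad(r\to\infty).
\end{equation}

\subsection{The schedule}
Let the sequence $(\beta_r)$ repeat periodically a reduced word for the longest element of the Weyl group.
Any two flags are joined by a gallery of this type, possibly with repetitions.
Fix a sequence of flags in which each point of a countable dense subset of $\Fl$ occurs infinitely often.

At the start of the $s$-th period, choose such a gallery from the current flag to the $s$-th flag of the sequence.
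In each phase of the period, let $\zeta_r$ be a point of the current $\beta_r$-panel closest to the next flag of the gallery.
Panels vary continuously, and a period has a bounded number of phases.
So \eqref{e-flag} shows that the error in the last phase of the period tends to $0$ as $s\to\infty$.
This proves (iii), and with it Proposition \ref{p-ray}.\qed

\subsection{Segments of the ray}\label{ss33}
Let $w=\eta_{i+1}\cdots\eta_{i'}$ and $k=i'-i$.
We have $\|w\|_\alpha\ge\|\eta_{\le i'}\|_\alpha/\|\eta_{\le i}\|_\alpha$.
So Proposition \ref{p-ray}(i) gives $f_\alpha(w)\le C_0k$ for all $\alpha$, with $C_0$ independent of $R$.

\medskip\noindent
{\bf Definition.}~{\it Let $\mathscr W_k$ be the set of words $w$ of length $k$ in the forward letters such that $f_\alpha(w)\le C_0k$ for all $\alpha$, and which have a factorization $w=w'Aw''$ of the following kind.
All letters of $A$ have one type, all letters of $w''$ have one type, and $a=|A|$ satisfies $|w'|\le\lambda a$ and $k\le4a/\lambda$.}

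\medskip
Every segment of $\eta$ of length $k$ belongs to $\mathscr W_k$.
To see this, write it as $w^0w^1w^2$, where $w^2$ is its part in the last phase it meets, and $w^1$ is its part in the preceding phase.
If $w^0$ is not empty, then $w^1$ is a whole phase, so in all cases $|w^0|\le\lambda|w^1|$.
If $|w^1|\ge\lambda|w^2|/2$, take $A=w^1$.
Otherwise take $A=w^2$, with $w''$ empty.

\section{Detours are rare}\label{s4}

A {\it detour} for a word $w$ of length $k$ is a word $\xi$, of some length $N\geq1$, such that $\xi\in wZ$ and
\[
\xi_{\le j}\notin w_{\le t}Z\qquad\text{for }0<j<N,\ 0\le t\le k .
\]
Let $\Phi(w)$ be the total weight of the detours for $w$.
Following $w$ itself has weight $p^k$.
The next estimate says that, on average over $w$, detours weigh much less.

\begin{theorem}\label{t-detour}
Let $\tau>0$.
If $m$ is large enough, and then $R$ is large enough, there is a constant $B$ such that
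$\sum_{w\in\mathscr W_k}\Phi(w)\le B\tau^k$ for all $k$.
\end{theorem}

The proof occupies this section.
We may assume that $k$ is large.
We fix $|w'|$, $a$ and the types of $A$ and $w''$, which costs a factor $C^k$.
We also fix a simple root $\alpha$ different from the type of $A$.
All norms are taken in $V_\alpha$.

\subsection{Reading the word $A$}\label{ss41}
Call a letter $b=w_{t+1}$ of $A$ {\it clean} if $\|w_{>t}\|\ge e^{-R/2}\|b\|\,\|w_{>t+1}\|$.
Since $f_\alpha(w)\le C_0k$, at most $2C_0k/R$ letters are not clean.
For large $R$ this is at most $\lambda a$.
A clean letter satisfies
\begin{equation}\label{e-clean}
\|x_b\wedge w_{>t}\|=O(e^{-R/2})\,\|w_{>t}\|,
\end{equation}
where $x\wedge M$ denotes the map $y\mapsto x\wedge My$.

Say that $M\in\Gamma$ {\it points to} $b$ if $\|x_b\wedge M\|<e^{-R/4}\|M\|$.
By Lemma \ref{l-generic}(iii), $M$ points to at most one forward $\alpha$-proximal letter.
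By \eqref{e-clean}, $w_{>t}$ points to $w_{t+1}$ when this letter is clean.

The {\it side data} of $w$ consist of $w'$, together with the positions and values of the letters of $A$ which are not clean.
The number of possible side data is at most
\begin{equation}\label{e-side}
C^k m^{2\lambda a}=C^km^{\varphi a/4}.
\end{equation}
The side data and the product of $w$ modulo $Z$ determine $w$.
Indeed, we read $A$ from the left by the previous paragraph, and $w''$ is then determined by (PP).

\subsection{Long detours and detours with many failures}\label{ss42}
By \eqref{e-rho}, the detours of length $N>\sqrt R\,k$ contribute at most $C(n_0m)^k\rho^{\sqrt R\,k}$.
This is at most $C\tau^k$ for large $R$.

From now on we fix $N\le\sqrt R\,k$, and we condition on the set of times at which a long letter is used.
Let $L$ be the number of these times.
It suffices to bound the conditional contribution by $O(1)\,C^km^{-\varphi a/4}$.
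Indeed $a\ge\lambda k/4$, so this bound is at most $O(1)(\tau/2)^k$ for large $m$, and the sum over $N$ only adds a factor $\sqrt R\,k$.

Draw the letters of $\xi$ from right to left.
By \eqref{e-fail}, each long letter fails with conditional probability at most $C/m$.
Consider the detours with $e>\varphi a$ failures.
By Lemma \ref{l-additive}(ii) they have $e\ge e_0$, where $e_0=\max\{\varphi a,\,L/D-k\}$.
For large $m$, the probability of this event is at most
\[
2^L(C/m)^{e_0}\le2^{Dk}(2^DC/m)^{e_0}\le2^{Dk}m^{-\varphi a/2}.
\]
By \ref{ss41}, the number of words $w$ for which a given $\xi$ is a detour is at most \eqref{e-side}.
So these detours contribute at most $C^km^{-\varphi a/4}$.

\subsection{The remaining detours}\label{ss43}
We are left with the pairs $(\xi,w)$ for which $e\le\varphi a$.
For these, $L\le2Dk$.
We show that many letters of $\xi$ can take only boundedly many values.

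\subsubsection{}
For $M\in\Gamma\setminus Z$, let $\mathscr L(M)$ be the set of $\alpha$-proximal letters $\ell$ with the following property: there is a forward $\alpha$-proximal letter $b$ such that
\[
\|x_b\wedge M\|\ge e^{-R/4}\|M\|\qquad\text{and}\qquad|x_b\wedge Mx_\ell|\le e^{-R/3}\|M\|.
\]

\begin{lemma}\label{l-list}
For large $R$ we have $|\mathscr L(M)|\le C_1+C_1^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{l-generic}(iv), either $\ell$ or $b$ lies in a set of $C_1$ letters depending only on $M$.
For a given $b$, the map $Y=x_b\wedge M$ satisfies $|Yx_\ell|\le e^{-R/12}\|Y\|$.
By Lemma \ref{l-generic}(ii), this leaves at most $C_1$ possibilities for $\ell$.
\end{proof}

\subsubsection{}
We read $w$ and $\xi$ simultaneously.
A {\it state} is a pair $(t,j)$ such that $j=N$ or $\xi_{j+1}$ is long.
We attach to it the element
\[
M=(w_{\le t})^{-1}\xi_{\le j}\in\Gamma,\qquad\text{so that}\qquad M\,\xi_{>j}\in w_{>t}Z .
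\]
We start with $t=|w'|$ and the least possible $j\ge1$, and we stop when $t=|w'|+a$.
In the state $(t,j)$, with $b=w_{t+1}$, we make one of three moves.
\begin{enumerate}
\item[(a)] If $b$ is not clean, increase $t$ by $1$.
\item[(b)] If $b$ is clean and $M$ points to $b$, increase $t$ by $1$.
\item[(c)] Otherwise, increase $j$ past the long letter $\xi_{j+1}$ and the short letters which follow it.
\end{enumerate}
Move (c) does not occur when $j=N$, by \eqref{e-clean}.
So in move (c) we have $0<j<N$, and $M\notin Z$ because $\xi$ is a detour.
There are at most $L+k$ moves.

A letter $\ell=\xi_{j+1}$ read in a move (c) is {\it marked} if it is $\alpha$-proximal and does not fail.

\begin{lemma}\label{l-marked}
For large $R$, every marked letter belongs to $\mathscr L(M)$, where $M$ is attached to the state in which the letter is read.
Moreover, at least $2\varphi a-1$ letters are marked.
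\end{lemma}

\begin{proof}
Let $Y$ be a norm one multiple of $\xi_{>j}$.
As $\ell$ is $\alpha$-proximal and does not fail, $Y=x_\ell\otimes\psi+O(e^{-R})$ for a linear form $\psi$ of norm at least $1/2$.
The map $MY$ is proportional to $w_{>t}$, and $b$ is clean.
So \eqref{e-clean} gives $\|x_b\wedge MY\|=O(e^{-R/2})\|M\|$.
Therefore $|x_b\wedge Mx_\ell|=O(e^{-R/2})\|M\|$.
Since $M$ does not point to $b$, we get $\ell\in\mathscr L(M)$.

At most $\lambda a$ letters of $A$ are not clean.
So some move (b) is made after $s\ge a/2$ letters of $A$ have been read.
In the corresponding state we have $\xi_{\le j}=w'A_{\le s}M$.
Let $y$ be a unit vector with $|My|=\|M\|$.
Then $My$ is at projective distance at most $e^{-R/4}$ from $x_b$, and (PP) gives
\[
\|A_{\le s}M\|\ge e^{-O(s)}\,\|M\|\prod_{i\le s}\|A_i\| .
\]
On the other hand, $\|\Lambda^2A_i\|=O(e^{-R})\|A_i\|^2$ and $\|\Lambda^2M\|\le\|M\|^2$.
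Hence $\gap_\alpha(A_{\le s}M)\ge Rs/2$ for large $R$.
By \eqref{e-cond},
\[
\gap_\alpha(\xi_{\le j})\ge Ra/4-DR\lambda a\ge Ra/8 .
\]

Let $L'$ be the number of $\alpha$-proximal letters in $\xi_{\le j}$.
Since $N\le4\sqrt R\,a/\lambda$, the term $O(N)$ in Lemma \ref{l-additive}(i) is at most $Ra/16$ for large $R$.
That lemma then gives $L'+e\ge a/(16D)=4\varphi a$.
All these $L'$ letters are marked, except for the failing ones and possibly $\xi_1$.
This leaves at least $4\varphi a-2e-1\ge2\varphi a-1$ marked letters.
\end{proof}

\subsubsection{}
Fix an ordering of the letters.
The {\it record} of $(\xi,w)$ consists of:
\begin{enumerate}
\item[--] the side data of $w$;
\item[--] the sequence of moves, with the indication of those in which a marked letter is read;
\item[--] the rank of each marked letter in its list $\mathscr L(M)$.
\end{enumerate}
By \eqref{e-side}, Lemma \ref{l-list} and the bound $L\le2Dk$, there are at most $C^km^{\varphi a/4}$ records.

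The record determines the times of the marked letters.
Together with the unmarked letters of $\xi$, it determines the pair $(\xi,w)$, as one sees by replaying the moves.
The current $M$ is known at each stage.
The letter read is given by the side data in a move (a), by the letter to which $M$ points in a move (b), and by its rank in a marked move (c).
This recovers $\xi$ and $A$, and (PP) then recovers $w''$.

Conditionally on the times of the long letters, the letters of $\xi$ are independent, and each long letter has probability at most $1/m$.
Summing over the unmarked letters, we see from Lemma \ref{l-marked} that one record contributes at most $m^{1-2\varphi a}$.
The total is at most $m\,C^km^{-\varphi a}$.
This is the bound required in \ref{ss42}, and Theorem \ref{t-detour} is proved.\qed

\section{The conditioned walk}\label{s5}

We now combine the ray of Section \ref{s3} with the estimate of Section \ref{s4}.

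\subsection{Proof of the divergence theorem}
Choose $m$ and $R$ so that Theorem \ref{t-detour} holds with $\tau=\varepsilon/(2n_0)$, and so that Proposition \ref{p-ray} applies.
Write $y_j=\eta_{\le j}$.
For large $R$ the cosets $y_jZ$ are distinct, by Proposition \ref{p-ray}(i).
Set
\[
W_r=\bigcup_{j\in J_r}y_jZ,\qquad
q(i,i')=p^{-(i'-i)}\,\Phi(\eta_{i+1}\cdots\eta_{i'}),\qquad
q_r=\sum_{i<\min J_r,\ i'>\max J_r}q(i,i').
\]

\subsubsection{}
A segment of $\eta$ of length $k$ lies in $\mathscr W_k$, and it takes any given value with probability at most $m^{-k}$.
Since $pm=\varepsilon/n_0$, Theorem \ref{t-detour} gives
\[
{\bf E}\,q(i,i+k)\le(pm)^{-k}B\tau^k=B\,2^{-k}.
\]
Thus ${\bf E}\,q_r\le B\sum_{k>L_r/2}k2^{-k}$, which is summable in $r$.
We fix an outcome $\eta$ such that $\sum_rq_r<\infty$.

\subsubsection{}
Let $n>T_r$, and consider a path from $1$ to $y_n$ which avoids $W_r$.
Look at its successive visits to the set $\bigcup_jy_jZ$.
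Two consecutive visits must take place in $y_iZ$ and $y_{i'}Z$, with $i<\min J_r$ and $i'>\max J_r$.
Between them, the path follows a detour for $\eta_{i+1}\cdots\eta_{i'}$.

By \eqref{e-green} and admissibility, multiplying an argument of $\Gr$ by an element of $Z$ changes its value by a bounded factor.
So the total weight of these paths is at most
\[
C\sum_{i,i'}\Gr(1,y_i)\,q(i,i')\,p^{i'-i}\,\Gr(y_{i'},y_n)
\ \le\ C\sum_{i,i'}q(i,i')\,\Gr(1,y_i)\,\Gr(y_i,y_n)
\ \le\ C\,q_r\,\Gr(1,y_n),
\]
where we used \eqref{e-green} twice.
Let $H_r(x)$ be the probability that the $\mu$-walk started at $1$ first enters $W_r$ at $x$.
We have shown that
\[
\sum_{x\in W_r}H_r(x)\,\frac{\Gr(x,y_n)}{\Gr(1,y_n)}\ \ge\ 1-Cq_r .
\]

\subsubsection{}
Let $h_0$ be a cluster point of $(y_n)$ in the Martin boundary.
The set $W_r$ is finite, so we may pass to the limit:
\[
{\bf P}^{h_0}(\text{the chain visits }W_r)=\sum_{x\in W_r}H_r(x)h_0(x)\ \ge\ 1-Cq_r .
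\]
By the Borel-Cantelli lemma, the chain ${\bf P}^{h_0}$-almost surely visits all but finitely many of the sets $W_r$.
Decompose $h_0$ into minimal harmonic functions.
The same statement then holds under ${\bf P}^h$ for almost every component $h$.

For such an $h$, parts (ii) and (iii) of Proposition \ref{p-ray} apply to the points visited.
Almost surely, for every $\zeta\in\Fl$ there is a subsequence along which $\zeta(Y_n)\to\zeta$ and $\operatorname{reg}(Y_n)\ge c|\kappa(Y_n)|\to\infty$.
In view of \ref{ss11}, this proves the divergence theorem.\qed

\subsection{Proof of the non-covering theorem}
Take a trajectory $(Y_n)$ which converges to the minimal point $h$ and has the property just established.
If the orbit map extended continuously at $h$, then $(Y_no)$ would converge in $\overline X$.
But its cluster set contains the closed orbit of $\overline X$ in the group-theoretic and Satake cases.
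In the visual case it meets the interior of every chamber.
In each case it has more than one point.\qed

\medskip
The same trajectory shows a little more.
Suppose that a Hausdorff space receives continuous maps from the Martin compactification and from the group-theoretic compactification, and that these maps agree along the orbit of $o$.
Then the second map is constant on $\Fl$.

\subsection{The example of ${\rm SL}_3$}
Here $\Fl$ is the set of pairs formed by a point and a line through it in the projective plane.
Up to bounded factors, the long letters are ${\rm diag}(t^2,t^{-1},t^{-1})$ and ${\rm diag}(t,t,t^{-2})$, with $|t|_F$ large.
Letters of the first kind keep the attracting point of the product almost fixed.
Meanwhile the steering moves the product through the tree, or the hyperbolic space, attached to this point, until the attracting line has turned to a prescribed position.
Letters of the second kind then keep the line almost fixed and slide the point along it.
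Three phases lead from any flag to any other.

\subsection{Discussion}
The rank hypothesis makes each $z_\beta$ non-trivial and provides a root $\alpha\ne\beta$.
The root $\beta$ is used for steering, and the root $\alpha$ for counting.
As recalled in the introduction, both theorems fail in rank one.

We do not determine the Martin boundary of $(\Gamma,\mu)$.
The minimal points found here are negligible for the harmonic measure, since almost every unconditioned trajectory converges in the visual compactification \cite{KM}.
The letters added to $\mu_0$ are very long, so the argument does not decide whether the covering property holds for a walk given in advance, such as the simple random walk on the elementary matrices of ${\rm SL}_3({\bf Z})$.
Finally, the non-covering theorem concerns extensions of the orbit map.
We do not study equivariant maps defined on the boundary alone.

\begin{thebibliography}{GGPY}

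\bibitem[AMS]{AMS} H. Abels, G. Margulis and G. Soifer, {\it Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995), 1--30.

\bibitem[An]{An} A. Ancona, {\it Positive harmonic functions and hyperbolicity}, in: Potential theory, surveys and problems, Lecture Notes in Math. 1344, Springer, 1988, 1--23.

\bibitem[Be]{Be} Y. Benoist, {\it Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, {\it Random walks on reductive groups}, Springer, 2016.

\bibitem[Dy]{Dy} E. B. Dynkin, {\it Boundary theory of Markov processes (the discrete case)}, Russian Math. Surveys 24 (1969), no. 2, 1--42.

\bibitem[GGPY]{GGPY} I. Gekhtman, V. Gerasimov, L. Potyagailo and W. Yang, {\it Martin boundary covers Floyd boundary}, Invent. Math. 223 (2021), 759--809.

\bibitem[Go1]{Go1} S. Gou\"ezel, {\it Martin boundary of random walks with unbounded jumps in hyperbolic groups}, Ann. Probab. 43 (2015), 2374--2404.

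\bibitem[Go2]{Go2} S. Gou\"ezel, {\it Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022), 635--671.

\bibitem[GJT]{GJT} Y. Guivarc'h, L. Ji and J. C. Taylor, {\it Compactifications of symmetric spaces}, Progress in Math. 156, Birkh\"auser, 1998.

\bibitem[GR]{GR} Y. Guivarc'h and B. R\'emy, {\it Group-theoretic compactification of Bruhat-Tits buildings}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 871--920.

\bibitem[HM]{HM} R. Howe and C. C. Moore, {\it Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem[Ka]{Ka} V. Kaimanovich, {\it The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000), 659--692.

\bibitem[KM]{KM} A. Karlsson and G. Margulis, {\it A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999), 107--123.

\bibitem[Le]{Le} F. Ledrappier, {\it Poisson boundaries of discrete groups of matrices}, Israel J. Math. 50 (1985), 319--336.

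\bibitem[RT]{RT} B. R\'emy and B. Trojan, {\it Martin compactifications of affine buildings}, arXiv:2105.14807.

\bibitem[RTW]{RTW} B. R\'emy, A. Thuillier and A. Werner, {\it Bruhat-Tits theory from Berkovich's point of view. I}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 461--554.

\bibitem[Ti]{Ti} J. Tits, {\it Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. 247 (1971), 196--220.

\bibitem[Wo]{Wo} W. Woess, {\it Random walks on infinite graphs and groups}, Cambridge Tracts in Math. 138, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
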